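\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\D}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The real Wishart model with general covariance.\\ An asymptotic product formula for the eigenvalue density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The joint eigenvalue density of a real Wishart matrix in the class $W_{\R}(\Sigma,M)$ contains an integral over $O(N)$. We evaluate this density, with a relative error that tends to zero in probability, when $\Sigma-I$ may have full rank and need not be small. We let $N/M\to y\in(0,1)$ and assume that the limiting spectrum is regular and that all spikes are subcritical. The answer is a product of one and two body factors, in which the Vandermonde determinant is replaced by $\prod|\lambda_i-\lambda_j|^{1/2}|\varphi(\lambda_i)-\varphi(\lambda_j)|^{1/2}$. The function $\varphi$ is given by a Riemann map. It follows that, after a deterministic change of variable, the whole vector of sample eigenvalues is contiguous to GOE eigenvalues. We also obtain the likelihood ratio between two such covariance matrices as an explicit linear statistic. This gives the asymptotically most powerful eigenvalue test for a weak spike in correlated noise.
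\end{abstract}

\section{Introduction}
Take $M>N$ independent centred Gaussian vectors in $\R^N$ with covariance $\Sigma$, and let $S$ be their sample covariance matrix. Its law is the real Wishart law $W_{\R}(\Sigma,M)$. We write $\sigma_1,\ldots,\sigma_N$ for the eigenvalues of $\Sigma$ and $\lambda_1\le\cdots\le\lambda_N$ for those of $S$. Any statistical procedure that does not depend on the choice of orthonormal basis sees the data only through the $\lambda_j$. Their joint probability density function (j.p.d.f.) is
\begin{equation}\label{eq:jpdf}
P(\lambda)=\frac{1}{Z}\prod_{i<j}|\lambda_i-\lambda_j|\prod_{j}\lambda_j^{\frac{M-N-1}{2}}
\int_{O(N)}e^{-\frac M2\tr(\Sigma^{-1}g\Lambda g^T)}\,\D g,
\end{equation}
where $\Lambda=\diag(\lambda_j)$ and $Z$ is explicit. We are interested in the regime in which $N$ and $M$ are large and comparable.

For complex data the group integral is a determinant, and this is the starting point of \cite{BBP}. For real data no such formula is known, and most work has concerned the spiked model of \cite{Johnstone}, in which $\Sigma-I$ has bounded rank. In rank one, Mo \cite{Mo1,Mo2} and Wang \cite{Wang} reduced the group integral to a contour integral of $\prod_j(t-\lambda_j)^{-1/2}$. Onatski, Moreira and Hallin \cite{OMH1,OMH2} evaluated it asymptotically for finitely many subcritical spikes, and so found the optimal tests in white noise; see also \cite{GM,JO}.

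Much less is known when $\Sigma-I$ has full rank. Matytsin \cite{Mat} and Guionnet and Zeitouni \cite{GZ} determined the logarithm of the integral up to $o(N^2)$. The finer expansions that we know of require a small coupling constant \cite{CGM,GN,FG}, which (\ref{eq:jpdf}) does not have. Particular statistics have been treated by methods that avoid the j.p.d.f. These include linear statistics \cite{BS,NY} and the extreme eigenvalues \cite{BV1,BV2,KY,LS,WKG}.

In this paper we determine the logarithm of the integral up to $o(1)$ at typical $\lambda$. To state the result, let $0<y<1$ and let $H$ be a probability measure with compact support in $(0,\infty)$. Put
\begin{equation}\label{eq:z}
z(\omega)=\omega+y\int\frac{\sigma\omega}{\omega-\sigma}\,\D H(\sigma),\qquad
\Omega=\Big\{\omega\in\mathbb C:\ y\int\frac{\sigma^2\,\D H(\sigma)}{|\omega-\sigma|^2}>1\Big\},
\end{equation}
where the last integral may be infinite.

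\begin{definition}
The pair $(y,H)$ is regular if $\Omega\cap\R$ contains $\supp H$ and is a finite union of open intervals with disjoint closures.
\end{definition}

For example, suppose $H$ has finite support, or is supported on finitely many intervals with a density bounded below. Then $(y,H)$ is regular for all but finitely many $y$.

For a regular pair, $\Omega$ is a union of Jordan domains $\Omega_1,\ldots,\Omega_n$. The function $z$ maps the upper arc of $\p\Omega_l$ bijectively onto an interval $I_l$, and we denote the inverse by $\omega(x)$. The Marchenko--Pastur law $\mu$ of $(y,H)$ has support $\bigcup I_l$ and density $\rho(x)=\im\omega(x)/(\pi y|\omega(x)|^2)$.

Choose a real base point in each $\Omega_l$. Let $f$ map $\Omega_l$ conformally onto the unit disc, with $f=0$ and $f'>0$ at the base point. For $x\in I_l$ define
\begin{equation}\label{eq:phi}
\begin{split}
\varphi(x)&=2\re f(\omega(x)),\qquad
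w(x)=\left(\frac{\varphi'(x)\rho(x)}{\sqrt{4-\varphi(x)^2}}\right)^{\frac12},\\
V(x)&=\frac12\int\log|x-x'|\,\D\mu(x')+\frac12\int_{I_l}\log|\varphi(x)-\varphi(x')|\,\D\mu(x').
\end{split}
\end{equation}
These functions extend analytically to disjoint compact intervals $J_l$ that contain the $I_l$ in their interiors. We write $J=\bigcup J_l$, and $x\sim x'$ if $x$ and $x'$ lie in the same $J_l$.

Our hypothesis on $\Sigma=\Sigma_N$ is the following.

\medskip\noindent{\bf Assumption A.} {\it As $N\to\infty$, $y_N=N/M\to y$ and $H_N=\frac1N\sum_k\delta_{\sigma_k}\to H$ weakly, where $(y,H)$ is regular. All $\sigma_k$ lie in a fixed compact subset of $\Omega\cap\R$.}
\medskip

The last condition says that spikes are subcritical. For $H=\delta_1$ it keeps $|\sigma_k-1|$ below the threshold $\sqrt y$ of \cite{BBP}. Under Assumption A the pair $(y_N,H_N)$ is regular for large $N$. In all formulae at finite $N$, the objects $\mu,\varphi,w,V$ are those of $(y_N,H_N)$ unless we say otherwise.

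Let $N_l$ be the number of $\sigma_k$ in $\Omega_l$, and let $\mathcal J$ be the set of ordered configurations with $N_l$ points in each $J_l$. The spectrum of $S$ lies in $\mathcal J$ with probability tending to one.

\begin{theorem}\label{thm:main}
Suppose Assumption A holds, and for $\lambda\in\mathcal J$ let
\begin{equation}\label{eq:Q}
Q(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|^{\frac12}\prod_{\substack{i<j\\ \lambda_i\sim\lambda_j}}|\varphi(\lambda_i)-\varphi(\lambda_j)|^{\frac12}\prod_{j=1}^Nw(\lambda_j)e^{-NV(\lambda_j)}.
\end{equation}
There are constants $C_N$ such that, when $\lambda$ is the spectrum of $S$,
\[
\frac{P(\lambda)}{C_NQ(\lambda)}\longrightarrow1\qquad\text{in probability.}
\]
\end{theorem}

By (\ref{eq:jpdf}), this is also a product formula for the integral over $O(N)$. The constant $C_N$ is given in (\ref{eq:Qbar}) by the GOE normalization and a Gaussian integral.

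\begin{remark}
For $\Sigma=I$ the domain $\Omega$ is a disc, $\varphi$ can be taken affine, and $w\propto x^{-1/2}$. In this case (\ref{eq:Q}) is exactly the Laguerre orthogonal ensemble. A density with two Vandermonde factors also occurs, exactly, for complex Hermitian matrices with an equispaced source \cite{CW}.
\end{remark}

The theorem controls all $N$ eigenvalues at once. Let $u$ be the increasing map from $I_l$ onto $[-2,2]$ that sends the normalized restriction of $\mu$ to the semicircle law. It is analytic on $J_l$, and we extend it arbitrarily outside $J$.

\begin{theorem}\label{thm:contig}
Under Assumption A, the law of $(u(\lambda_1),\ldots,u(\lambda_N))$ is mutually contiguous to the law of the concatenated ordered spectra of independent GOE matrices of sizes $N_1,\ldots,N_n$, each scaled to $[-2,2]$.
\end{theorem}

Thus every statement that holds with probability tending to one for these GOE spectra holds for the $u(\lambda_j)$, and conversely. The statement may involve any scales and any number of eigenvalues.

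Our last result compares two covariance matrices. Here $f$ and $\varphi$ are those of the limit $(y,H)$.

\begin{theorem}\label{thm:LR}
Let $\Sigma$ and $\tilde\Sigma$ satisfy Assumption A with the same $M$ and $H$, and with the same numbers $N_l$. Suppose that
\begin{equation}\label{eq:close}
\sum_k\Big(\frac1{\omega-\tilde\sigma_k}-\frac1{\omega-\sigma_k}\Big)
\end{equation}
is bounded on a neighbourhood of $\p\Omega$, uniformly in $N$. For $x$ near $I_l$ put
\begin{equation}\label{eq:gN}
g_N(x)=\frac12\sum_{\sigma_k\in\Omega_l}\log\big(1-f(\sigma_k)\varphi(x)+f(\sigma_k)^2\big)
-\frac12\sum_{\tilde\sigma_k\in\Omega_l}\log\big(1-f(\tilde\sigma_k)\varphi(x)+f(\tilde\sigma_k)^2\big).
\end{equation}
Multiply $g_N$ by a fixed smooth cutoff equal to $1$ near $\bigcup I_l$, and let $Y_N=\sum_jg_N(\lambda_j)$. Then the two eigenvalue laws are mutually contiguous, and under $\Sigma$
\[
\log\frac{\tilde P(\lambda)}{P(\lambda)}-\Big(Y_N-\E Y_N-\frac12\Var Y_N\Big)\longrightarrow0\qquad\text{in probability.}
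\]
\end{theorem}

The hypothesis covers finitely many subcritical spikes, and also changes of size $O(1/N)$ in every $\sigma_k$. For one spike in white noise, $g_N$ is $-\frac12\log(t-x)$ plus a constant for a suitable $t$, and we recover \cite{OMH1}. For correlated noise, Dobriban \cite{Dob} found the best test among linear statistics. By Theorem \ref{thm:LR} and the Neyman--Pearson lemma, if $\Var Y_N$ stays away from zero then the test based on $Y_N$ is asymptotically most powerful among all tests based on the eigenvalues.

\begin{remark}
Theorem \ref{thm:main} concerns typical $\lambda$ and gives no rate. It does not cover critical or supercritical spikes, or cusps of $\mu$.
\end{remark}

We now outline the proof. Section \ref{se:conf} contains the facts about $\varphi$. In Section \ref{se:lin} we show that $Q$ and $P$ have the same Gaussian limit for linear statistics. There we compare $Q$ with the GOE by a change of variable, as was done for $\beta$-ensembles in \cite{Shc,BFG}. The form of $Q$ is suggested by the Gaussian free field description of Wishart fluctuations \cite{DP}: the two Vandermonde factors are the Dirichlet energies outside and inside $\Omega$.

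The passage from linear statistics to densities uses a white Gaussian component of the data. The use of a Gaussian component is standard in proofs of local universality \cite{ESY}. The main new estimate, in Section \ref{se:smooth}, shows that after such a component is added, the law of the whole spectrum depends on the initial spectrum only through its linear statistics, up to a small error in total variation. In Section \ref{se:proof} we show that $Q$ approximately solves the corresponding heat equation, and we deduce Theorems \ref{thm:main} and \ref{thm:contig}. Theorem \ref{thm:LR} is proved in Section \ref{se:LR}.

\section{The conformal maps}\label{se:conf}
We use the following classical description of $\mu$ \cite{MP,SC}. The function $z$ maps $\mathbb C\setminus\overline\Omega$ conformally onto $\mathbb C\setminus\supp\mu$, and its inverse satisfies
\begin{equation}\label{eq:stieltjes}
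y\int\frac{\D\mu(x)}{z-x}+\frac{1-y}{z}=\frac1{\omega(z)}.
\end{equation}
It is convenient to put
\[
\Theta(\omega,\omega')=1-\frac{z(\omega)-z(\omega')}{\omega-\omega'}=y\int\frac{\sigma^2\,\D H(\sigma)}{(\omega-\sigma)(\omega'-\sigma)}.
\]

\begin{lemma}\label{le:geom}
Let $(y,H)$ be regular.
\begin{enumerate}
\item[(i)] Each $\p\Omega_l$ is an analytic Jordan curve, $I_l\subset(0,\infty)$, and $\mu(I_l)=H(\Omega_l)>0$.
\item[(ii)] The functions $\varphi$, $u$ and $\rho/\sqrt{4-\varphi^2}$ are analytic on $I_l$. There $\varphi'$, $u'$ and $\rho/\sqrt{4-\varphi^2}$ are positive, and $\varphi(I_l)=[-2,2]$.
\item[(iii)] Fix a compact subset of $\Omega\cap\R$. Every pair close to $(y,H)$ whose measure is supported in this set is regular. The functions in (ii), in the supremum norm on a fixed complex neighbourhood of $\bigcup I_l$, are $C^1$ functions of $y$ and of the restriction of $z$ to a neighbourhood of $\p\Omega$.
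\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Theta(\omega,\bar\omega)$ is strictly decreasing in $|\im\omega|$. On each real interval outside $\supp H$ it is strictly convex. Hence every interval of $\Omega\cap\R$ meets $\supp H$. Moreover the derivative at an endpoint is nonzero, since otherwise two intervals would touch. So the gradient of $\Theta(\omega,\bar\omega)$ does not vanish on $\p\Omega$, which is therefore analytic. Since $y<1$, the set $\overline\Omega$ does not meet $(-\infty,0]$, and $I_l\subset(0,\infty)$. By (\ref{eq:stieltjes}),
\[
\mu(I_l)=\frac1{2\pi iy}\oint_{\p\Omega_l}\frac{z(\omega)}{\omega^2}\,\D\omega=H(\Omega_l).
\]

On $\p\Omega$, the equation $z'(\omega)=0$ means $\Theta(\omega,\omega)=\Theta(\omega,\bar\omega)$, which forces $\omega$ to be real. At the two real points of $\p\Omega_l$ the zero of $z'$ is simple. Parametrize $\p\Omega_l$ by $f(\omega)=e^{i\vartheta}$. Then $x=z(\omega)$ is an even analytic function of $\vartheta$, whose only critical points are nondegenerate ones at $0$ and $\pi$. So $x$ is an analytic function of $\varphi=2\cos\vartheta$ with positive derivative. Also $\im\omega/\sin\vartheta$ is even, analytic and positive, which gives the claim about $\rho$.

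Write $u=2\cos\theta$. Then $\theta$ is determined by
\[
\theta-\sin\theta\cos\theta=\pi\,\mu\big(I_l\cap[x,\infty)\big)/\mu(I_l).
\]
The two sides are odd analytic functions of $\theta$ and $\vartheta$ respectively. Their derivatives have double zeros at $0$ and $\pi$ and are positive in between. Hence $\theta$ is an odd analytic diffeomorphism of $\vartheta$, and (ii) follows. Part (iii) is proved in the Appendix.
\end{proof}

Let $\ell(x,x')=\log|x-x'|$. Let $\ell_\varphi(x,x')=\log|\varphi(x)-\varphi(x')|$ if $x\sim x'$ and $\ell_\varphi=0$ otherwise, and define $\ell_u$ in the same way. We denote the integral operators with these kernels by $U$, $U_\varphi$ and $U_u$, and we put
\[
A=-\tfrac12(U+U_\varphi).
\]
Let $\mathcal C$ be the space of signed measures $a(x)(4-\varphi(x)^2)^{-1/2}\D x$ on $\bigcup I_l$, with $a$ analytic, that have mass zero on each $I_l$.

For a signed measure $\eta$ with mass zero on each $I_l$, put $\hat\eta(z)=\int\log(z-x)\,\D\eta(x)$. In the interior of $I_l$,
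\[
\hat\eta(x+i0)=U\eta(x)+i\pi\eta((x,\infty)).
\]
Consider a function of $\omega$ that is holomorphic on a neighbourhood of $\mathbb C\setminus\Omega$, real on the real axis and zero at infinity. Its imaginary part on $\p\Omega_l$ is odd and analytic in $\vartheta$, so it equals $\hat\eta(z(\omega))$ for some $\eta\in\mathcal C$.

The next lemma computes $U_\varphi\eta$. The sign $\doteq$ means equality up to a constant on each $I_l$.

\begin{lemma}\label{le:inside}
Let $\eta$ have mass zero on each $I_l$, and suppose it has a density of the form allowed in $\mathcal C$, together with possible atoms at the endpoints. Let $h$ be holomorphic in $\Omega_l$, real on the real axis, with bounded imaginary part, and continuous up to the open arcs of $\p\Omega_l$. If $\im h(\omega(x))=-\im\hat\eta(x+i0)$ in the interior of $I_l$, then $U_\varphi\eta(x)\doteq\re h(\omega(x))$ there.
\end{lemma}

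\begin{proof}
The map $\Phi=f+1/f$ sends $\Omega_l$ onto the complement of $[-2,2]$ in the Riemann sphere. It sends the upper half of $\Omega_l$ to the lower half plane. The function $\int_{I_l}\log(\Phi(\omega)-\varphi(x'))\,\D\eta(x')$ is holomorphic in $\Omega_l$ and has bounded imaginary part. Its value at $\omega(x)$ is $U_\varphi\eta(x)-i\pi\eta((x,\infty))$. So it has the same imaginary part as $h$ on both open arcs, and it differs from $h$ by a constant.
\end{proof}

\section{Linear statistics}\label{se:lin}
For $\lambda\in\mathcal J$ let
\[
\xi=\sum_j\delta_{\lambda_j}-N\mu .
\]
It has mass zero on each $J_l$. Let $R(\lambda)$ be the density on $\mathcal J$ of the preimage under $u$ of the GOE spectra in Theorem \ref{thm:contig}:
\[
R(\lambda)=\prod_l\frac1{Z_{N_l}}\prod_{\substack{i<j\\ \lambda_i,\lambda_j\in J_l}}|u(\lambda_i)-u(\lambda_j)|\prod_{\lambda_j\in J_l}u'(\lambda_j)e^{-N_lu(\lambda_j)^2/4}.
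\]
Here $Z_{N_l}$ is the GOE normalization.

The kernel $\kappa=\frac12\ell+\frac12\ell_\varphi-\ell_u$ is analytic on $J\times J$, and $\kappa(x,x)=\frac12\log\varphi'-\log u'$. Since $U_u\mu\doteq\mu(I_l)u^2/4$ on $I_l$, we have
\[
V\doteq\int\kappa(\cdot,x')\,\D\mu(x')+\mu(I_l)u^2/4 .
\]
This gives the analytic extension of $V$. Now expand $\sum_{i<j}\kappa(\lambda_i,\lambda_j)$ around $N\mu$ and use $\rho\propto u'\sqrt{4-u^2}$. We find that $Q$ is a constant multiple of $Re^T$, where
\begin{equation}\label{eq:T}
T(\xi)=\frac12\xi^{\otimes2}(\kappa)+\xi(g_*),\qquad g_*=\frac14\log\frac{\varphi'\,(4-u^2)}{4-\varphi^2}.
\end{equation}

We next collect the results that we take from the literature. Let $e_1,e_2,\ldots$ be the trigonometric system on an interval containing $J$ in its interior, multiplied by a fixed cutoff equal to $1$ on $J$. Put $\|\xi\|_r^2=\sum_kk^{-2r}\xi(e_k)^2$. Then $|\xi(g)|\le C\|g\|_{C^{r+1}(J)}\|\xi\|_r$. Let $\gamma_j$ be the $(j-\frac12)/N$ quantile of $\mu$.

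\begin{proposition}\label{pro:known}
Under Assumption A the following hold for both $P$ and $R$.
\begin{enumerate}
\item[(a)] The set $\mathcal J$ has probability tending to one, and $\sum_j(\lambda_j-\gamma_j)^2\to0$ in probability.
\item[(b)] For some $r_*$, all moments of $\|\xi\|_*:=\|\xi\|_{r_*}$ on $\mathcal J$ are bounded in $N$.
\item[(c)] In the topology of $\|\cdot\|_*$, $\xi$ converges in law to a Gaussian limit. We call it $\WW$ under $P$ and $\GG$ under $R$.
\end{enumerate}
For large real $z,z_1,z_2$, with $\omega_i=\omega(z_i)$, the law $\WW$ satisfies
\begin{equation}\label{eq:BS}
\E\hat\xi(z)=\frac12\log z'(\omega(z)),\qquad
\Cov(\hat\xi(z_1),\hat\xi(z_2))=2\log\frac{\omega_1-\omega_2}{z_1-z_2}.
\end{equation}
Under $\GG$, $\xi=\xi^0+\sum_{l}\sum_{k\ge1}\zeta_{lk}\eta_{lk}$ with independent standard Gaussians $\zeta_{lk}$. In the coordinate $u=2\cos\theta$ on $I_l$, the measure $\eta_{lk}$ is $\pi^{-1}\sqrt{2k}\cos k\theta\,\D\theta$, and $\xi^0$ is $-\D\theta/2\pi$ plus atoms of mass $\frac14$ at both endpoints.
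\end{proposition}

Part (a) follows from the rigidity theorems of \cite{KY} for $P$ and \cite{EYY} for $R$. They show that the $j$th eigenvalue from an edge is within $N^{-2/3+\varepsilon}j^{-1/3}$ of its quantile, with probability $1-O(N^{-D})$ for every $\varepsilon,D>0$. The regularity hypotheses of \cite{KY} are that the edges are separated from each other and from zero, that their preimages under $z$ are separated from the $\sigma_k$, and that the density is bounded below inside each $I_l$. They hold by Lemma \ref{le:geom}.

For (b), $\E\xi(g)$ is bounded for each smooth compactly supported $g$, by \cite{NY} for $P$ and \cite{Sch} for $R$. The uniform boundedness principle gives $|\E\xi(g)|\le C\|g\|_{C^{r_0}}$ for some $r_0$. Gaussian concentration bounds every moment of $\xi(g)-\E\xi(g)$ in terms of $\|g\|_{C^1}$. Summing over the $e_k$ gives (b). Increasing $r_*$ by one also gives tightness.

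The limits in (c) are then those of \cite{BS} and \cite{Joh}. Formula (\ref{eq:BS}) is the real case of \cite[Theorem 1.1]{BS}, written in the variable $\omega=-1/\underline m$. It determines $\WW$, because polynomials are dense.

\begin{proposition}\label{pro:tilt}
For a regular pair, $c=\E_{\GG}\,e^T$ is finite and $c^{-1}e^T\GG=\WW$.
\end{proposition}

\begin{proof}
The $\eta_{lk}$ are orthonormal for the form $-\eta(U_u\eta)$ on $\mathcal C$. In this basis the form $\eta^{\otimes2}(\kappa)$ has exponentially decaying entries. It therefore defines a trace class operator $\mathcal K$ with range in $\mathcal C$. For nonzero $\eta\in\mathcal C$,
\[
\langle\eta,(1-\mathcal K)\eta\rangle=\eta(A\eta)>0,
\]
by positivity of the logarithmic energy. So all eigenvalues of $\mathcal K$ are less than one. Hence $e^T\in L^p(\GG)$ for some $p>1$, and $c^{-1}e^T\GG$ is Gaussian with covariance $(1-\mathcal K)^{-1}$. In other words, under this law
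\begin{equation}\label{eq:cov}
\Cov\big(\xi(A\eta),\xi(g)\big)=\eta(g),\qquad\eta\in\mathcal C.
\end{equation}
Its mean is the unique $\bar\xi\in\xi^0+\mathcal C$ with $U_u(\bar\xi-\xi^0)+\int\kappa(\cdot,x')\D\bar\xi(x')+g_*\doteq0$. Since $U_u\xi^0=\frac14\log(4-u^2)$, this equation is
\begin{equation}\label{eq:mean}
A\bar\xi\doteq\frac14\log\frac{\varphi'}{4-\varphi^2}.
\end{equation}
We check that (\ref{eq:cov}) and (\ref{eq:mean}) agree with (\ref{eq:BS}).

Fix a large real $z_2$. Define $\eta\in\mathcal C$ by
\[
\hat\eta(z)=2\log\frac{\omega-\omega_2}{z-z_2}=-2\log(1-\Theta(\omega,\omega_2)).
\]
Lemma \ref{le:inside} applies with $h=-2\log(\omega_2-\omega)$. It gives $U_\varphi\eta\doteq-2\log|\omega-\omega_2|$, and so $A\eta\doteq\log(z_2-x)$. Thus (\ref{eq:cov}) gives the covariance in (\ref{eq:BS}).

Now let $\bar\xi$ be the measure with transform $\frac12\log z'(\omega)$. Since $z'$ has simple zeros at the real points of $\p\Omega$, this measure has atoms of mass $\frac14$ at the edges and lies in $\xi^0+\mathcal C$. Take $h=-\frac12\log\big(f'/(1-f^2)\big)$. On the upper arc $\Phi'=\varphi'z'$, and therefore
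\[
\frac{f'}{1-f^2}=\frac{\Phi'}{4-\Phi^2}=\frac{\varphi'\,z'}{4-\varphi^2}.
\]
The arguments of $f'/(1-f^2)$ and of $z'$ both tend to $\pi/2$ at the right end of the arc, so they agree on it. By Lemma \ref{le:inside},
\[
U_\varphi\bar\xi\doteq-\frac12\log\frac{\varphi'|z'|}{4-\varphi^2}.
\]
Together with $U\bar\xi=\frac12\log|z'|$, this gives (\ref{eq:mean}).
\end{proof}

We can now fix the constant in Theorem \ref{thm:main1def}\label{thm:main1def}\unskip\footnote{Throughout, $c$ and $T$ in (\ref{eq:Qbar}) are computed from $(y_N,H_N)$.} by setting
\begin{equation}\label{eq:Qbar}
\bar Q=C_NQ=c^{-1}e^TR .
\end{equation}
In the coordinate $u$ the law $\GG$ is fixed. Since $e^T\in L^p(\GG)$, the constant $c$ is $C^1$ in the sense of Lemma \ref{le:geom}(iii).

\section{Smoothing by a white Gaussian component}\label{se:smooth}
Let $X_s=X_0+M^{-1/2}B_s$, where $B$ is an $N\times M$ matrix of independent Brownian motions. The eigenvalues of $X_sX_s^T$ form a Markov process with generator
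\begin{equation}\label{eq:L}
L=\frac2M\sum_j\frac1m\,\p_j\,\lambda_jm\,\p_j,\qquad m(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|\prod_j\lambda_j^{\frac{M-N-1}{2}}.
\end{equation}
Here $L$ is the radial part of $\frac1{2M}$ times the Laplacian, and $m$ is the radial part of Lebesgue measure.

Fix $\tau>0$. Let $\psi$ be any measurable function of the spectrum with $|\psi|\le1$, and put
\[
F=e^{\tau L}\psi,\qquad v_j=\p F/\p\lambda_j.
\]
For distinct eigenvalues, $v[i_1,\ldots,i_k]$ denotes the divided difference of the values $v_{i_1},\ldots,v_{i_k}$ at the nodes $\lambda_{i_1},\ldots,\lambda_{i_k}$.

\begin{lemma}\label{le:dd}
For $1\le k\le N$,
\[
\frac4k\Big(\frac\tau M\Big)^k\sum_{i_1,\ldots,i_k\ \mathrm{distinct}}\lambda_{i_1}\cdots\lambda_{i_k}\,v[i_1,\ldots,i_k]^2\le1.
\]
\end{lemma}

\begin{proof}
As a function of the matrix, $F(X)=\E\psi(X+\sqrt{\tau/M}\,Z)$, where $Z$ has independent standard Gaussian entries. For a set $\mathcal T$ of matrix entries, the mixed derivative is
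\[
\p_{\mathcal T}F=(M/\tau)^{|\mathcal T|/2}\,\E\Big[\psi\prod_{e\in\mathcal T}Z_e\Big].
\]
These products of the $Z_e$ are orthonormal, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{\mathcal T}(\tau/M)^{|\mathcal T|}(\p_{\mathcal T}F)^2\le1.
\end{equation}

Take $X=(\diag(\sqrt{\lambda_j}),0)$ and $\mathcal T=\{(i_1,i_2),(i_2,i_3),\ldots,(i_k,i_1)\}$. Add $t_1,\ldots,t_k$ to these entries. This changes only a $k\times k$ block $X'$, which becomes cyclic bidiagonal. Each proper minor of $X'$ is a monomial or zero, and
\[
\det X'=\prod_a\sqrt{\lambda_{i_a}}+(-1)^{k-1}\prod_at_a .
\]
By the Cauchy--Binet formula, modulo $t_1^2,\ldots,t_k^2$,
\[
\det(x-X'X'^T)=\prod_a(x-\lambda_{i_a})-2\prod_at_a\sqrt{\lambda_{i_a}}.
\]
To this order, $\lambda_{i_b}$ moves by $2\prod_at_a\sqrt{\lambda_{i_a}}\big/\prod_{a\ne b}(\lambda_{i_b}-\lambda_{i_a})$. Therefore
\[
\p_{\mathcal T}F=2\sqrt{\lambda_{i_1}\cdots\lambda_{i_k}}\;v[i_1,\ldots,i_k].
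\]
Each such $\mathcal T$ arises from exactly $k$ ordered tuples, so the lemma follows from (\ref{eq:bessel}).
\end{proof}

The lemma forces $v_j$ to be a smooth function of $\lambda_j$ wherever the spectrum is dense. This gives the following estimate, where $|\cdot|$ is the Euclidean norm.

\begin{proposition}\label{pro:smooth}
Suppose Assumption A holds, and fix $\tau$ and $r$. There are $\delta,C,c_0>0$ such that the following holds for large $N$ and all $\psi$ with $|\psi|\le1$. If $\lambda,\tilde\lambda$ are ordered and $|\lambda-\gamma|,|\tilde\lambda-\gamma|\le\delta$, then
\[
|F(\lambda)-F(\tilde\lambda)|\le C\big(\|\xi-\tilde\xi\|_r+|\lambda-\tilde\lambda|^2+e^{-c_0N}\big).
\]
\end{proposition}

\begin{proof}
By continuity we may assume that each configuration has distinct points. Let $\lambda$ be any such configuration with $|\lambda-\gamma|\le\delta$. For small $\delta$ the $\lambda_j$ are bounded below, so Lemma \ref{le:dd} gives
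\begin{equation}\label{eq:dd}
\sum_{i_1,\ldots,i_k\ \mathrm{distinct}}v[i_1,\ldots,i_k]^2\le(C_0N)^k,
\end{equation}
with $C_0$ independent of $k$, $N$, $\delta$ and $\psi$.

Cover the limiting support by finitely many open intervals $D$ of length $d$, centred at points of that support. By Lemma \ref{le:geom}(ii), each has mass at least $2\alpha$, where $\alpha=c_1d^{3/2}$. Choose $d$ so small that
\[
\varepsilon=d\,(2C_0/\alpha)^{1/2}\le\tfrac14 .
\]
Then choose $\delta$ so small that, for large $N$, each $D$ contains $n_D\ge\alpha N$ of the $\lambda_j$, and all $\lambda_j$ lie in a fixed compact subset of $J\cap\bigcup D$.

Let $k=\lfloor n_D/2\rfloor$. Draw distinct indices $i_1,\ldots,i_k$ uniformly from those with $\lambda_i\in D$, and average the Newton interpolation polynomial over this choice:
\[
p_D(x)=\E\sum_{j=1}^kv[i_1,\ldots,i_j]\prod_{a<j}(x-\lambda_{i_a}).
\]
For $j\le k$ there are at least $(n_D/2)^j$ ordered $j$-tuples. So (\ref{eq:dd}) gives $\E\,v[i_1,\ldots,i_j]^2\le(2C_0/\alpha)^j$. For complex $x$ within distance $d$ of $D$, it follows that
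\[
|p_D(x)|\le(2d)^{-1}\sum_{j\ge1}(2\varepsilon)^j\le(2d)^{-1}.
\]
Hence each derivative of $p_D$ is bounded on $D$, uniformly in $N$, $\lambda$ and $\psi$.

Let $\lambda_i\in D$. The interpolation error at $\lambda_i$ is zero if $i$ is a node. Otherwise it is at most $d^k|v[i_1,\ldots,i_k,i]|$. Using (\ref{eq:dd}) again,
\[
|v_i-p_D(\lambda_i)|\le d^k\big((C_0N)^{k+1}(n_D/2)^{-k}\big)^{1/2}\le(C_0N)^{1/2}\varepsilon^k.
\]
Now join the $p_D$ by a fixed partition of unity and take an antiderivative. We obtain a function $g_\lambda$ with $\|g_\lambda\|_{C^{r+2}(J)}\le C$ and $v_i=g_\lambda'(\lambda_i)+O(e^{-2c_0N})$ for all $i$.

Apply this at each point $\lambda^t=(1-t)\lambda+t\tilde\lambda$, which satisfies the same hypotheses. By Taylor's formula,
\[
\frac{\D}{\D t}F(\lambda^t)=\sum_iv_i\,(\tilde\lambda_i-\lambda_i)
=\sum_i\big(g_{\lambda^t}(\tilde\lambda_i)-g_{\lambda^t}(\lambda_i)\big)+O\big(|\lambda-\tilde\lambda|^2+e^{-c_0N}\big).
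\]
The last sum is $(\tilde\xi-\xi)(g_{\lambda^t})$. Integrating over $0\le t\le1$ completes the proof.
\end{proof}

\section{An approximate solution of the heat equation}\label{se:proof}
For $0\le s\le\tau$ let $\Sigma_s=\Sigma-(\tau-s)I$. We choose $\tau$ so small that Lemma \ref{le:geom}(iii) applies to all the shifted measures, with the same $J$ and the same base points. Each $\Sigma_s$ then satisfies Assumption A, and the $N_l$ do not depend on $s$. A subscript $s$ indicates the objects that belong to $\Sigma_s$.

If $X_0$ has independent Gaussian columns with covariance $\Sigma_0/M$, then $X_sX_s^T$ has law $W_{\R}(\Sigma_s,M)$. So $P_s/m$ solves $\p_sh=Lh$. We will show that $\bar Q_s/m$ nearly solves the same equation. The bounds in Proposition \ref{pro:known}(b) are uniform in $s$, since the results quoted there apply along any sequence $s_N$.

\subsection{The error term}
Put
\[
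W=\log(\bar Q_s/m),\qquad \Gamma(F,G)=\frac2M\sum_j\lambda_j\,\p_jF\,\p_jG,\qquad
\mathcal E=\p_sW-LW-\Gamma(W,W),
\]
so that $(\p_s-L)e^W=\mathcal Ee^W$. With $\nu=\frac1N\sum_j\delta_{\lambda_j}$ and $y=y_N$, a direct computation gives
\begin{equation}\label{eq:Lg}
\begin{split}
L\sum_jg(\lambda_j)&=N\Big[(1-y)\nu(g')+y\,\nu^{\otimes2}\Big(\frac{xg'(x)-x'g'(x')}{x-x'}\Big)\Big]+y\,\nu(xg''),\\
\Gamma\Big(\sum_jg(\lambda_j),\sum_j\tilde g(\lambda_j)\Big)&=2y\,\nu(xg'\tilde g').
\end{split}
\end{equation}

By (\ref{eq:T}) and (\ref{eq:Qbar}), $W=N^2W_0(\nu)+NW_1(\nu)-\log c$ up to a constant independent of $s$. Here $W_0$ is quadratic and $W_1$ is affine in $\nu$, and both have analytic kernels. It follows from (\ref{eq:Lg}) that $\mathcal E=N^2\mathcal E_0(\nu)+N\mathcal E_1(\nu)+\mathcal E_2(\nu)$, where the $\mathcal E_i$ are polynomials of degree at most three in $\nu$. Substituting $\nu=\mu_s+\xi/N$, we get
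\begin{equation}\label{eq:E}
\mathcal E=N^2a_0+N\big(a_1+\xi(e)\big)+\mathcal P(\xi)+O\big(N^{-1}(1+\|\xi\|_*)^3\big).
\end{equation}
The numbers $a_0,a_1$, the analytic function $e$ and the quadratic polynomial $\mathcal P$ depend on $N$ and $s$ only through the pair $(y_N,H_{N,s})$. By Lemma \ref{le:geom}(iii) they are continuous functions of this pair.

We also need the operators $\p_s+L$ and $L+\Gamma(W,\cdot)$ applied to $\xi(g)$. In both cases the term of order $N$ vanishes. For $\p_s+L$, this says that $\p_s\mu_s(g)$ equals the bracket in (\ref{eq:Lg}) at $\nu=\mu_s$. That identity holds for every regular pair, by the Marchenko--Pastur theorem applied to $\p_s\E\sum g(\lambda_j)=\E L\sum g(\lambda_j)$.

The operator $L+\Gamma(W,\cdot)$ is (\ref{eq:L}) with $m$ replaced by $\bar Q_s$. Its term of order $N$ is
\[
2yN\int xg'(x)\,\frac{\D}{\D x}\Big(\frac12(U+U_\varphi)\mu_s-V\Big)\D\mu_s(x),
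\]
which is zero by (\ref{eq:phi}).

Both expressions therefore have the form
\begin{equation}\label{eq:drift}
g^{(0)}+\xi(g^{(1)})+O\big(N^{-1}(1+\|\xi\|_*)^2\big).
\end{equation}
The coefficients are linear in $g$, continuous in the pair, and controlled by a fixed $C^k$ norm of $g$. We now fix $r$ much larger than $r_*$ and $k$, and write $\|\xi\|=\|\xi\|_r$. Then these operators can be applied term by term to the series defining $\|\xi\|^2$, and the result is bounded by a polynomial in $\|\xi\|_*$.

\subsection{Vanishing of the error term}
Fix a smooth $b\ge0$ on $J$ that vanishes near all the supports and is at least $1$ near $\p J$. Note that $\xi(b)=\sum b(\lambda_j)$, and that $\xi(b)=0$ almost surely under $\WW_s$. By a test function we mean
\[
F=G\big(s,\|\xi\|^2,\xi(b),\xi(g_1),\ldots,\xi(g_j)\big),
\]
extended by zero outside $\mathcal J$. Here the $g_i$ are smooth, and $G$ is smooth, compactly supported, and zero when $\xi(b)>\frac12$. Such an $F$ is a smooth compactly supported function of the matrix $X$.

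Consider a sequence of functions $\Psi_{N,s}(\xi)$ that vanish outside the support of a test function. Suppose that they are bounded by a fixed polynomial in $\|\xi\|_*$, and that they converge to a continuous $\Psi_s$ uniformly on $\|\cdot\|_*$-bounded sets. Since $T$ is bounded on the support of a test function, Propositions \ref{pro:known} and \ref{pro:tilt} give
\begin{equation}\label{eq:same}
\lim_N\int\Psi_{N,s}\,P_s\,\D\lambda=\lim_N\int\Psi_{N,s}\,\bar Q_s\,\D\lambda=\E_{\WW_s}\Psi_s .
\end{equation}
Both integrals are bounded uniformly in $N$ and $s$.

\begin{lemma}\label{le:vanish}
For every regular pair, $a_0=a_1=0$ and $e$ is constant on each $J_l$. For the limiting pair $(y,H_s)$ and almost every $s$, $\mathcal P(\xi)=0$ almost surely under $\WW_s$.
\end{lemma}

\begin{proof}
Let $F$ be a test function supported in $0<s<\tau$. Since $L$ is symmetric with respect to $m$,
\[
\iint(\p_s+L)F\;P_s\,\D\lambda\,\D s=0,\qquad
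\iint(\p_s+L)F\;\bar Q_s\,\D\lambda\,\D s=-\iint F\mathcal E\,\bar Q_s\,\D\lambda\,\D s.
\]
By (\ref{eq:Lg}) and (\ref{eq:drift}), the limit (\ref{eq:same}) applies to $\Psi_{N,s}=(\p_s+L)F$. The two left hand sides therefore have the same limit, and
\begin{equation}\label{eq:weak}
\iint F\mathcal E\,\bar Q_s\,\D\lambda\,\D s\longrightarrow0 .
\end{equation}

Divide (\ref{eq:weak}) by $N^2$, and use (\ref{eq:E}) and (\ref{eq:same}). We obtain $\int a_0(y,H_s)\,\E_{\WW_s}F\,\D s=0$ for every $F$. By continuity in $s$, $a_0(y,H)=0$. Every regular pair is the limit of some sequence satisfying Assumption A, so $a_0$ vanishes for every regular pair. In particular it vanishes exactly at $(y_N,H_{N,s})$, and the first term of (\ref{eq:E}) is absent.

Next divide (\ref{eq:weak}) by $N$. In the same way we find that $a_1+\xi(e)$ is orthogonal to all test functions, so it vanishes almost surely under $\WW$. As $\WW$ is equivalent to $\GG$, the function $e$ is constant on each $I_l$. By analyticity it is constant on each $J_l$. Then $\xi(e)=0$ on $\mathcal J$, and $a_1=0$. This again holds for every regular pair, so the second term of (\ref{eq:E}) is absent too.

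Finally, (\ref{eq:weak}) itself now gives $\int\E_{\WW_s}[F\mathcal P]\,\D s=0$ for every $F$. This is the last claim.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:contig}}
Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $K\ge1$ put
\[
\chi=\chi_0(\|\xi\|^2/K^2)\,\chi_0(4\xi(b)).
\]
Then
\[
(\p_s-L)(\chi e^W)=(\chi\mathcal E+\mathcal D\chi)\,e^W,\qquad
\mathcal D=(\p_s+L)-2\big(L+\Gamma(W,\cdot)\big).
\]

By Lemma \ref{le:vanish} and (\ref{eq:same}), $\iint\chi|\mathcal E|\bar Q_s\,\D\lambda\,\D s\to0$. By (\ref{eq:drift}), $|\mathcal D\chi|$ is bounded by a polynomial in $\|\xi\|_*$ that does not depend on $K$. It vanishes unless $\|\xi\|\ge K$ or $\xi(b)\ge\frac14$. So (\ref{eq:same}) gives
\[
\limsup_N\iint|\mathcal D\chi|\,\bar Q_s\,\D\lambda\,\D s\le\epsilon(K),
\]
where $\epsilon(K)$ denotes a quantity that tends to zero as $K\to\infty$.

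Now apply Duhamel's formula for the heat equation. Uniformly over $|\psi|\le1$,
\begin{equation}\label{eq:duhamel}
\Big|\int\psi\,\chi\bar Q_\tau\,\D\lambda-\int(e^{\tau L}\psi)\,\chi\bar Q_0\,\D\lambda\Big|\le\epsilon(K)+o(1).
\end{equation}
For the true density we have exactly $\int\psi P_\tau=\int(e^{\tau L}\psi)P_0$. It remains to compare the two initial measures.

We have $\chi\bar Q_0\le C_KR_0$. By Proposition \ref{pro:known}(a), there are $\delta_N\to0$ such that both $P_0$ and $\chi\bar Q_0$ give vanishing mass to the complement of $\{|\lambda-\gamma|\le\delta_N\}$. On this set, Proposition \ref{pro:smooth} shows that $e^{\tau L}\psi$ is within $o(1)$ of a bounded Lipschitz function of $\xi$. One may take the infimum over $\tilde\lambda$ in the set of $e^{\tau L}\psi(\tilde\lambda)+C\|\xi-\tilde\xi\|$, truncated to $[-1,1]$. The Lipschitz constant and the error are uniform in $\psi$.

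The law of $\xi$ converges weakly to $\WW_0$ under $P_0$, and to $\chi\WW_0$ under $\chi\bar Q_0$. Weak convergence is uniform over bounded Lipschitz functions, so
\[
\sup_{|\psi|\le1}\Big|\int(e^{\tau L}\psi)(P_0-\chi\bar Q_0)\,\D\lambda\Big|\le\E_{\WW_0}(1-\chi)+o(1).
\]
Together with (\ref{eq:duhamel}), this gives
\[
\limsup_N\|P-\chi\bar Q\|_{L^1}\le\epsilon(K).
\]

Let $\mathcal A_K=\{\lambda\in\mathcal J:\|\xi\|\le K,\ \xi(b)=0\}$. Every cutoff with a larger parameter equals $1$ on $\mathcal A_K$. Letting that parameter tend to infinity, we obtain
\begin{equation}\label{eq:L1}
\lim_{N\to\infty}\int_{\mathcal A_K}|P-\bar Q|\,\D\lambda=0\qquad\text{for every }K.
\end{equation}
Since $\liminf_NP(\mathcal A_K)\to1$ as $K\to\infty$, Markov's inequality gives $\bar Q/P\to1$ in probability. This is Theorem \ref{thm:main}.

We also have $\liminf_NR(\mathcal A_K)\to1$. On $\mathcal A_K$ the ratio $\bar Q/R=e^T/c$ is bounded above and below, uniformly in $N$. So (\ref{eq:L1}) shows that $P$ and $R$ are mutually contiguous. This is Theorem \ref{thm:contig}. \qed

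\section{Likelihood ratios}\label{se:LR}
We now prove Theorem \ref{thm:LR}. It is enough to show that every subsequence has a further subsequence along which the conclusion holds. Put
\[
d_N(\omega)=\sum_k\log\frac{\omega-\tilde\sigma_k}{\omega-\sigma_k}.
\]
The $N_l$ agree, so $d_N$ is single valued near $\mathbb C\setminus\Omega$. It is bounded there, by (\ref{eq:close}) and the maximum principle. Define $\eta_N\in\mathcal C$ by $\hat\eta_N(z(\omega))=d_N(\omega)$, using the limiting pair. After passing to a subsequence, $d_N$ converges, and so $\eta_N\to\eta\in\mathcal C$.

We first show that $g_N\doteq A\eta_N$. For real $\sigma\in\Omega_l$, the function
\[
h_\sigma=\log\frac{\omega-\sigma}{(f-f(\sigma))(1-f(\sigma)f)}
\]
is holomorphic in $\Omega_l$. On the upper arc the denominator equals $f\,|1-f(\sigma)f|^2$, so there
\[
h_\sigma=\log(\omega-\sigma)-i\vartheta-\log\big(1-f(\sigma)\varphi+f(\sigma)^2\big).
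\]
For $\sigma\notin\Omega_l$, let $h_\sigma$ be the branch of $\log(\pm(\omega-\sigma))$ that is real on $\Omega_l\cap\R$. Apply Lemma \ref{le:inside} to $h=\sum_k(h_{\sigma_k}-h_{\tilde\sigma_k})$. The terms $i\vartheta$ cancel, and we get $A\eta_N\doteq g_N$. In particular $g_N$ converges to $A\eta$ near $\bigcup I_l$, up to constants on each interval. Cauchy's formula and (\ref{eq:close}) show that these constants are bounded.

Next we compare the two densities. By (\ref{eq:close}), the functions $z$ for $\Sigma$ and $\tilde\Sigma$ differ by $O(1/N)$ near $\p\Omega$. By Lemma \ref{le:geom}(iii), so do $\varphi$, $u$, $w$ and $V$. Hence $N(\tilde\mu-\mu)$ is bounded in $\|\cdot\|_*$.

To identify its limit, integrate (\ref{eq:stieltjes}):
\[
\int\log(z-x)\,\D\mu(x)=\int\log(\omega-\sigma)\,\D H(\sigma)+\Big(\frac1y-1\Big)\log\frac\omega z+\frac1y\Big(\frac z\omega-1\Big).
\]
The right hand side is stationary in $\omega$ at $\omega=\omega(z)$. It follows that $N(\tilde\mu-\mu)\to\eta$. Thus the limit law of $\xi=\sum\delta_{\lambda_j}-N\mu$ under $\tilde P$ is $\WW$ shifted by $\eta$.

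In $\log(\tilde Q/Q)$, the two body kernel is $O(1/N)$ and the one body term is $O(1)$, both in the supremum norm on a complex neighbourhood. Expand around $N\mu$ and pass to a further subsequence. We get an analytic function $g$ and constants $k_N$ such that, on each $\mathcal A_K$,
\[
\log\frac{\tilde C_N\tilde Q}{C_NQ}=\xi(g)+k_N+o(1).
\]
The limit (\ref{eq:L1}) holds on $\mathcal A_K$ for both covariances. For large $K$ this set has probability close to one under both. So $k_N$ is bounded, and we may assume that $k_N\to k$. Then
\begin{equation}\label{eq:tilt2}
\int_{\mathcal A_K}\big|\tilde P-e^{\xi(g)+k}P\big|\,\D\lambda\longrightarrow0\qquad\text{for every }K.
\end{equation}

This proves mutual contiguity. It also shows that the limit law of $\xi$ under $\tilde P$ is $e^{\xi(g)+k}\WW$. Hence
\[
k=-\E_{\WW}\,\xi(g)-\tfrac12\Var_{\WW}\xi(g),
\]
and this law is $\WW$ shifted by $\Cov(\xi,\xi(g))$. We already know that the shift is $\eta$, and by (\ref{eq:cov}) we have $\eta=\Cov(\xi,\xi(A\eta))$. So $\xi(g-A\eta)$ has variance zero, which means that $g\doteq A\eta$.

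By Proposition \ref{pro:known}, $Y_N-\E Y_N-(\xi(g)-\E_{\WW}\,\xi(g))\to0$ in probability, and $\Var Y_N\to\Var_{\WW}\xi(g)$. The theorem now follows from (\ref{eq:tilt2}). \qed

\section*{Appendix: Dependence of the conformal maps on the covariance}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
We prove Lemma \ref{le:geom}(iii). Enlarge the given compact set so that it is a union of closed intervals, one in each component of $\Omega\cap\R$, and contains $\supp H$. At each of its points,
\[
y\int\frac{\sigma^2\,\D H(\sigma)}{(\omega-\sigma)^2+\delta^2}>1
\]
for some $\delta>0$. The left hand side is continuous in $(\omega,y,H)$. By compactness, the set stays inside $\Omega$ for all nearby pairs. Away from this set, $\Theta(\omega,\bar\omega)$ and its derivatives vary continuously with the pair, and the crossings of the level $1$ are transversal. So nearby pairs are regular.

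Let $p$ be the inverse of $f$ on $\Omega_l$. It extends conformally past the disc $|\zeta|\le1+\varepsilon$ for some $\varepsilon>0$, and near the unit circle it satisfies
\begin{equation}\label{eq:p}
\Theta\big(p(\zeta),p(1/\zeta)\big)=1.
\end{equation}
This equation involves only the values of $z$ near $\p\Omega$. We regard it as an equation for a power series $p$ with real coefficients, with $p(0)$ equal to the base point and with norm $\sum|p_k|(1+\varepsilon)^k$. The left hand side belongs to the corresponding Banach algebra of real Laurent series invariant under $\zeta\mapsto1/\zeta$. It depends analytically on $p$ and $z$.

Differentiating (\ref{eq:p}) in $\zeta$ shows that $a(\zeta)=\zeta p'(\zeta)\,\p_1\Theta(p(\zeta),p(1/\zeta))$ is invariant under $\zeta\mapsto1/\zeta$. It has no zero on the unit circle, because the gradient of $\Theta(\omega,\bar\omega)$ does not vanish on $\p\Omega$. For small $\varepsilon$ it has no zero in the annulus. The linearization of (\ref{eq:p}) is
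\[
\delta p\longmapsto a(\zeta)\big(q(\zeta)+q(1/\zeta)\big),\qquad q=\frac{\delta p}{\zeta p'},
\]
which is an isomorphism. By the implicit function theorem, $p$ is a smooth function of $z$. The functions $\varphi$, $\rho/\sqrt{4-\varphi^2}$ and $u$ are obtained from $p$, $z$ and $y$ by the operations in the proof of Lemma \ref{le:geom}(ii). These operations are smooth after shrinking the complex neighbourhood, which completes the proof.

\end{document}
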